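# Anisotropic Gaussian random fields: A necessary and sufficient condition for the capacity criterion, and applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Gaussian random fields that are stationary, or have stationary increments, and whose canonical pseudo-metric is described by doubling gauge functions. We prove that their polar sets are the sets of zero capacity, in every state space dimension, if and only if the volume of the canonical balls decays with an exponent larger than the number of parameters. In that case, hitting probabilities are bounded above and below by the same capacity. The spectral measure is otherwise arbitrary, and no local nondeterminism is assumed. The upper bound comes from a criterion that does not require stationarity. With it we characterize the polar sets of systems of linear stochastic wave equations in any spatial dimension, and of linear heat equations with fractional-colored noise.

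*MSC:* 60G60, 60G15, 60J45, 60H15.
*Keywords:* capacity, hitting probabilities, polar sets, critical dimension, systems of linear SPDEs.

## 1. Introduction

This article addresses the problem of deciding which sets are hit by a Gaussian random field. Let $X=\{X(x),\,x\in\mathbb R^d\}$ be a continuous centred Gaussian field with values in $\mathbb R^D$ and i.i.d. components. Suppose that, for nearby points, its canonical pseudo-metric satisfies
$$\mathfrak d(x,y)\asymp\rho(x,y):=\max_{j\le d}q_j(|x_j-y_j|),\tag{1.1}$$
where $q_1,\dots,q_d$ are gauge functions. Under mild non-degeneracy conditions, one has estimates of the form
$$c\,\mathrm{Cap}(A)\le \mathbb P(X(I)\cap A\neq\emptyset)\le C\,\mathcal H(A),\tag{1.2}$$
for a suitable capacity and a suitable Hausdorff measure. For power gauges, see Biermé, Lacaux and Xiao [1] and Dalang and Sanz-Solé [7]. More general gauges are treated by Hinojosa-Calleja and Sanz-Solé [9], who ask what the critical dimension is in that setting, and when points are polar there. The recent upper bound of [6] for nonlinear heat equations also has the form (1.2).

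The two sides of (1.2) have different null sets, so they do not characterize polarity. For Brownian motion, Kakutani's theorem says that capacity is the right quantity. Khoshnevisan and Shi [10] proved the same for the Brownian sheet, and Dalang and Nualart [5] for hyperbolic equations in the plane. These proofs rest on a Markov-type structure. Beyond such cases, the sharp results we know of concern points. Dalang, Mueller and Xiao [4] treat the critical dimension for power gauges. Hakiki, Lee and Xiao [8] treat logarithmic corrections under strong local nondeterminism. They conjecture a general integral test for points, and describe the problem for general sets as unresolved.

Define
$$V(\tau)=\prod_{j=1}^d q_j^{-1}(\tau),\qquad \mathfrak g(z)=1+\int_{|z|\wedge1}^1\frac{V(\tau)}{\tau^{D+1}}\,d\tau .$$
Our main result, Theorem 4.1, concerns fields that are stationary or have stationary increments. It states that
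$$\mathbb P(X(I)\cap A\ne\emptyset)\asymp \mathrm{Cap}_{\mathfrak g}(A)\tag{1.3}$$
holds in every dimension $D$ **if and only if** there are $C,\varepsilon>0$ such that
$$V(\theta\tau)\le C\,\theta^{d+\varepsilon}\,V(\tau),\qquad \theta,\tau\in(0,1].\tag{R}$$
When (R) fails and $D$ is large, some set of zero capacity is hit almost surely. For regularly varying gauges, (R) means that at least one index is smaller than $1$.

Under (R), polarity therefore depends on the canonical pseudo-metric alone. The result covers fields that are determined by their restriction to any open set, and fields that are differentiable in all directions but one. For singletons, it answers the question in [9] for this class of fields, and proves Conjecture 1.7 of [8] without the nondeterminism hypothesis.

The paper is organized as follows. Section 2 fixes the notation. Section 3 contains the abstract criteria, where stationarity is replaced by a decomposition into independent scales and a condition on three points. Section 4 proves Theorem 4.1. In Section 5 we obtain (1.3) for the wave equations of [7], in every spatial dimension, and for the heat equations of [9]. Section 6 contains two auxiliary lemmas.

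The proof of the upper bound does not use hitting times. We estimate the volume of the image of $I\times A$ under a map of the form $(x,a)\mapsto X(x)-a$. We push an equilibrium measure forward by this map, and show that a fixed proportion of $I\times A$ is sent into the set where the Hardy–Littlewood maximal function of the image measure is large. That set has small volume. We repeat the argument at finer scales on what is left. The remaining mass decays exponentially in the number of repetitions, while the cost of a repetition grows only polynomially.

Several ingredients come from earlier work. The decomposition into frequency bands, and the reduction of polarity to the volume of an image, are taken from Talagrand [14] and from [4]. The dyadic form of the energy is as in Pemantle and Peres [12]. The principle that overlaps can be propagated through scales to make an image small is used for Favard length by Nazarov, Peres and Volberg [11]. For random Cantor sets, see [13, 15, 3, 2].

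We do not decide whether (R) and the two-point hypotheses of [1, 9] imply (1.3) in the absence of any independence between scales. Nor do we treat multiplicative noise.

## 2. Preliminaries and notations

A *box* is a product of non-degenerate compact intervals, and $|E|$ is the Lebesgue measure of a set $E$. Gaussian fields are centred and $\mathbb R^D$-valued, with i.i.d. components. We write $\|\cdot\|$ for the $L^2(\Omega)$ norm of one component.

The gauges $q_j$ are concave increasing bijections of $[0,1]$, extended by $1$ on $[1,\infty)$. They satisfy the doubling condition $q_j^{-1}(\tau)\le Cq_j^{-1}(\tau/2)$. Repetitions are allowed. Put $r_k=2^{-k}$ for $k\in\mathbb Z$ and, for $k\ge0$,
$$\ell_{j,k}=q_j^{-1}(r_k),\qquad s_{j,k}=\ell_{j,k}/r_k,\qquad g_k=V(r_k)\,r_k^{-D}.$$
By concavity, $1=s_{j,0}\ge s_{j,1}\ge\cdots$, and $|x-y|\le C\rho(x,y)$ on boxes. Condition (R) is equivalent to the existence of $L$ such that
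$$\prod_j s_{j,k+L}\le\tfrac12\prod_j s_{j,k}\quad\text{for all }k\ge0.\tag{2.1}$$
Moreover,
$$\mathfrak g(z)\asymp1+\sum_{k\ge0}g_k1_{\{|z|\le r_k\}}.\tag{2.2}$$

The energy of a measure is $\mathcal E(\mu)=\iint\mathfrak g(a-b)\,\mu(da)\mu(db)$. The capacity $\mathrm{Cap}_{\mathfrak g}(A)$ is the reciprocal of the infimum of $\mathcal E$ over probability measures on $A$. If $V(\tau)=\tau^Q$, it is comparable, on subsets of a fixed ball, to the Bessel–Riesz capacity $\mathrm{Cap}_{D-Q}$. Capacity is inner regular on Borel sets, and so is the hitting probability, by Choquet's theorem. It is therefore enough to compare them on compact sets.

We use three standard facts.

**(F1)** If $\|Z(x)\|\le r$ and $\|Z(x)-Z(y)\|\le\rho(x,y)$ on a subset of a box with $\rho$-diameter at most $r$, then $\mathbb E\sup|Z|\le Cr$ there. This follows from Dudley's bound and doubling. Any Gaussian field with $\mathbb E\sup|Z|\le r$ satisfies $\mathbb P(\sup|Z|>\Lambda r)\le Ce^{-c\Lambda^2}$.

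**(F2)** A Gaussian vector $\zeta$ with mean $b$ and covariance $\sigma^2\mathrm{Id}_D$ satisfies $\mathbb P(|\zeta|\le2r)\le Cr^D(|b|+\sigma+r)^{-D}$.

**(F3)** For a finite measure $\nu$ on $\mathbb R^D$, let $\mathcal M\nu(z)=\sup_{r>0}r^{-D}\nu(\bar B_r(z))$. Then $|\{\mathcal M\nu\ge t\}|\le C\nu(\mathbb R^D)/t$.

## 3. Criteria for hitting probabilities

Throughout this section, $X$ is a continuous Gaussian field on a box $I$, $N>0$ is fixed, and $f:I\to\mathbb R^D$ is a deterministic function with $|f(x)-f(y)|\le C\rho(x,y)$.

### 3.1. Upper bounds for hitting probabilities

*Hypotheses $(H_X)$.* The following hold for all $x,y,y'\in I$ and $n\ge0$.

1. $\|X(x)\|>0$ and $\|X(x)-X(y)\|\le C\rho(x,y)$.

2. $X(x)=\sum_{k\ge0}X_k(x)$ in $L^2(\Omega)$, where the $X_k$ are independent Gaussian fields with $C^1$ paths. The partial sums $X_{\le n}$ and the tails $X_{>n}$ satisfy
$$\|X_{>n}(x)\|\le Cr_n,\qquad \mathbb E\sup_{y:\,\rho(x,y)\le r_n}|\partial_jX_{\le n}(y)|\le C/s_{j,n},\quad j\le d.$$

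3. There are $L\ge1$, $\eta>0$ and, for each $k\ge L$, an index $j_k$ and a continuous, even, subadditive function $\delta_k:\mathbb R^d\to\mathbb R_+$ with the following properties. Here $w_k=\ell_{j_k,k}e_{j_k}$, $(e_j)$ is the canonical basis, and $Z_k=\sum_{k-L<i\le k+L}X_i$.

   (a) $\sum_{k\ge n\vee L}s_{j_k,k}/s_{j_k,n}\le C$.

   (b) If $\delta_k(y-x)>1$, then $\|Z_k(x)-\alpha Z_k(y)\|>\eta r_k$ for all $\alpha>0$.

   (c) If $w\in\{w_k,-w_k\}$, $\delta_k(y-x-w)\le2$ and $\delta_k(y'-x-w)\le2$, then
$$\|Z_k(x)-\alpha Z_k(y)-\alpha'Z_k(y')\|>\eta r_k\quad\text{for all }\alpha,\alpha'\in\mathbb R.$$

Condition 3 provides, at each scale, a displacement $w_k$ that hardly changes the low frequencies but is detected by the noise of that scale. Lemma 6.2 gives a simple test for (b) and (c).

**Remark 3.1.** The hypotheses pass to sub-boxes. They are also preserved when $X$ is multiplied by a positive $C^1$ function. For conditions 1 and 2, this follows from $|x-y|\le C\rho(x,y)$, $s_{j,n}\le1$ and $\mathbb E\sup_I|X_{\le n}|\le C$. In condition 3, only $\eta$ changes.

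**Theorem 3.1.** *Assume $(H_X)$. There is a constant $C$ such that, for every Borel set $A\subset[-N,N]^D$,*
$$\mathbb P\big((f+X)(I)\cap A\ne\emptyset\big)\le C\,\mathrm{Cap}_{\mathfrak g}(A).$$

We will deduce this from a bound on volumes.

**Proposition 3.1.** *Assume $(H_X)$. Let $\phi:I\times[-N,N]^D\to\mathbb R^D$ satisfy $|\phi(x,a)-\phi(y,b)|\le C(\rho(x,y)+|a-b|)$, and set $Y(x,a)=X(x)+\phi(x,a)$. Then $\mathbb E|Y(I\times A)|\le C\,\mathrm{Cap}_{\mathfrak g}(A)$ for all compact $A\subset[-N,N]^D$.*

*Cells and crowding*

For $k\ge0$, bisect the $j$-th side of $I$ the least number of times that makes the pieces no longer than $\ell_{j,k}$. This gives nested partitions of $I$ into rectangles with sides comparable to $\ell_{j,k}$ and $\rho$-diameter at most $r_k$. A *cell of level $k$* is a non-empty set $R\times(Q\cap A)$, labelled by $k$, where $R$ is such a rectangle and $Q$ is a half-open dyadic cube of side $r_k$.

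We write $u=(x,a)$, $v=(y,b)$, $v'=(y',b')$ for points of $I\times A$, and $v+w=(y+w,b)$. Let $Y_m=X_{\le m}+\phi$ and $\mathcal F_m=\sigma(X_0,\dots,X_m)$. Given a finite measure $\mu$ on $A$, set
$$\lambda=dx\otimes\mu,\qquad p_k(u)=r_k^{-D}\lambda(S_k(u)),$$
where $S_k(u)$ is the cell of level $k$ containing $u$.

Fix $\theta\in(0,1]$ and a cell $S$ of level $n$. Suppose that $S$ is partitioned into finitely many cells $S'$, with levels $n'=n'(S')\ge n$, such that
$$\sum_{k=n}^{n'}p_k\ge\theta\quad\text{on }S'.\tag{3.1}$$
Given $\Lambda\geq1$, we call $S'$ *crowded* if, for some $m\in[n,n']$, the set
$$B_m=\{v\in S:\ \mathrm{dist}(Y_m(v),Y_m(S'))\le\Lambda^2r_m\}$$
satisfies $\lambda(B_m)\ge\theta\Lambda^{-D-3}r_m^D$. This event belongs to $\mathcal F_{n'}$.

In the next two lemmas, constants do not depend on $A,\mu,S,\theta,\Lambda$ or the partition.

**Lemma 3.1.** *There are $c_0>0$ and $\Lambda_0$ such that, for $\Lambda\ge\Lambda_0$,*
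$$\sum_{S'}\lambda(S')\,\mathbb P(S'\text{ is crowded}\mid\mathcal F_n)\ge c_0\lambda(S)$$
*on an event $G\in\mathcal F_n$ with $\mathbb P(G^c)\le Ce^{-c\Lambda^2}$.*

*Proof.* Let $G$ be the event that $|\partial_jX_{\le n}|\le\Lambda/s_{j,n}$ for all $j$ on the rectangle of $S$. The bound on $\mathbb P(G^c)$ follows from condition 2 and (F1). From now on we work on $G$, all probabilities are conditional on $\mathcal F_n$, and $\Lambda$ is large. We may assume that $\eta=2^{-l}$ with $l\in\mathbb N$.

*Step 1. The conditional pseudo-metric.* For $u,v\in S$ and $k\in\mathbb Z$, put
$$\Delta(u,v)=|Y_n(u)-Y_n(v)|+\|X_{>n}(x)-X_{>n}(y)\|,$$
$$b_k(u)=r_k^{-D}\lambda\{v\in S:\Delta(u,v)\le r_k\},\qquad U_k(u)=\int_S\frac{\lambda(dv)}{(\Delta(u,v)\vee r_k)^{D}}.$$
Then
$$\tfrac12\sum_{i\le k}b_i\le U_k\le2^D\sum_{i\le k}b_i,\qquad U_k\le U_{k+1}\le2^DU_k.$$
By the triangle inequality,
$$\Delta(u,v)\le Kr_k\ \Longrightarrow\ U_k(v)\le(1+K)^DU_k(u).\tag{3.2}$$

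A cell of level $k\ge n$ in $S$ has $\Delta$-diameter at most $Cr_k+\Lambda\sum_j\ell_{j,k}/s_{j,n}$. This is at most $r_{k-h}$, for an integer $h\ge0$ with $2^h\le C\Lambda$. Hence $b_{k-h}\ge2^{-hD}p_k$, and (3.1) gives, on $S'$,
$$U_{n'}\ge\vartheta:=2^{-hD-1}\theta\ge c\,\theta\Lambda^{-D}.$$
Let $m(u)$ be the least integer $m$ with $U_m(u)\ge\vartheta$. Then $m(u)\le n'$ on $S'$, and
$$U_m(u)\le2^D\vartheta\quad\text{for }m\le m(u).\tag{3.3}$$

*Step 2. Heavy points.* Call $u$ *heavy* if $b_k(u)>\vartheta\Lambda^{-2}$ for some $k\le m(u)$. We claim that the cell $S'$ containing such a point is crowded with probability at least $1/2$.

If $k<n$, then $\lambda(S)\ge\vartheta\Lambda^{-2}r_n^D$. Also $B_n=S$, because $S$ has $\Delta$-diameter at most $C\Lambda r_n$. So $S'$ is crowded.

If $k\ge n$, each $v$ with $\Delta(u,v)\le r_k$ satisfies $\mathbb E|Y_k(v)-Y_k(u)|\le\sqrt D\,r_k$, and so lies in $B_k$ with probability at least $3/4$. By Markov's inequality, $\lambda(B_k)\ge\frac12\vartheta\Lambda^{-2}r_k^D$ with probability at least $1/2$. This proves the claim.

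We may therefore assume that the points that are not heavy carry at least half of the mass of $S$.

*Step 3. Separated pairs.* Call $k\in\mathbb Z$ *regular* if $k\ge n+L$, if $|w_k|$ is at most half of the $j_k$-th side of the rectangle of $S$, and if $\Lambda s_{j_k,k}\le s_{j_k,n}$. By 3(a) and $\ell_{j,k}\le 2^{n-k}\ell_{j,n}$, at most $C\Lambda$ integers $k>n-h$ are not regular. For $k\le n-h$, the terms $b_k=\lambda(S)r_k^{-D}$ form a geometric sequence. Hence, if $u$ is not heavy,
$$\sum_{k\le m(u),\ k\text{ not regular}}b_k(u)\le C\vartheta/\Lambda.\tag{3.4}$$

Let $k$ be regular. For every $v\in S$, at least one of the points $v\pm w_k$ belongs to $S$. By the definition of $G$, such a point is at $\Delta$-distance at most $(K-1)r_k$ from $v$, where $K\geq 1$ does not depend on $\Lambda$. Also, by 3(b),
$$\Delta(u,v)\le\eta r_k\ \Longrightarrow\ \delta_k(y-x)\le1.\tag{3.5}$$
For regular $k$, let $\Gamma_k^\pm$ be the set of pairs $(u,v)\in S^2$ such that
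$$\Delta(u,v)\le Kr_k,\qquad\delta_k(y-x\mp w_k)\le1,\qquad k+L\le m(u)\wedge m(v).$$

Suppose that $u$ is not heavy, and let $k^*$ be the largest $k$ with $U_k(u)<(2^L(1+K))^{-D}\vartheta$. Then $\sum_{k\le k^*}b_k(u)\ge c\vartheta$. If $k\le k^*$ and $\Delta(u,v)\le Kr_k$, then (3.2) gives $m(v)>k+L$. In particular, $m(u)>k+L$.

Thus, for regular $k\le k^*$, each point of the $\Delta$-ball of radius $\eta r_k$ about $u$ is moved by one of the translations $\pm w_k$ to a point $v$ with $(u,v)\in\Gamma_k^\pm$. These translations preserve $\lambda$. Using $\eta^Db_{k+l}\le b_k$ and (3.4), we obtain
$$\sum_{k,\pm}r_k^{-D}\lambda\{v:(u,v)\in\Gamma_k^\pm\}\ge\eta^D\!\!\sum_{k\le k^*,\ k\text{ regular}}\!\!b_{k+l}(u)\ge c\eta^D\vartheta-\frac{C\vartheta}{\Lambda}\ge c'\vartheta.$$

Now define, for every $u\in S$,
$$\Gamma_k^\pm(u)=\{v:(u,v)\in\Gamma_k^\pm,\ m(v)\ge m(u)\},\qquad t_k^\pm(u)=r_k^{-D}\lambda(\Gamma_k^\pm(u)).$$
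Exchanging $u$ and $v$ maps $\Gamma_k^+$ onto $\Gamma_k^-$. So the restriction $m(v)\ge m(u)$ retains at least half of the total mass of pairs. Together with (3.3), this gives
$$\int_S\sum_{k,\pm}t_k^\pm\,d\lambda\ge c\vartheta\lambda(S),\qquad\sum_{k,\pm}t_k^\pm(u)\le C\vartheta\quad\text{for all }u\in S.\tag{3.6}$$

*Step 4. Two moments.* Fix $u$, write $m=m(u)$, and let $E_v$ be the event $\{|Y_m(v)-Y_m(u)|\le r_m\}$. Set
$$\Xi_k^\pm=r_m^{-D}\int_{\Gamma_k^\pm(u)}1_{E_v}\,\lambda(dv),\qquad\Xi(u)=\sum_{k,\pm}\Xi_k^\pm.$$
If $v\in\Gamma_k^\pm(u)$, then $Z_k$ is an independent summand of $Y_m-Y_n$. By 3(c), the components of $Y_m(v)-Y_m(u)$ have standard deviation between $\eta r_k$ and $Kr_k$. The mean of this vector has length at most $Kr_k$. Hence $\mathbb P(E_v)\asymp(r_m/r_k)^D$ and $\mathbb E\,\Xi_k^\pm\asymp t_k^\pm$.

Moreover, $\eta r_k\le\Delta(u,v)\le Kr_k$, so the sets $\Gamma_k^\pm(u)$ have bounded overlap. Consequently, whenever $\Xi(u)>0$, we have $m\in[n,n']$ and
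$$\Xi(u)\le Cr_m^{-D}\lambda(B_m),\tag{3.7}$$
where $B_m$ refers to the cell $S'$ containing $u$.

Let $v,v'$ belong to the same set $\Gamma_k^\pm(u)$. On $E_v\cap E_{v'}$ we have $|Y_m(v)-Y_m(v')|\le2r_m$. By (F2) and $\|X_{>m}\|\le Cr_m$, the latter event has probability at most $Cr_m^D(\Delta(v,v')\vee r_m)^{-D}$. Given $Y_m(v)-Y_m(v')$, the components of $Y_m(u)-Y_m(v)$ are independent, and by 3(c) their variance is at least $\eta^2r_k^2$. Therefore
$$\mathbb E(\Xi_k^\pm)^2\le Cr_k^{-D}\int_{\Gamma_k^\pm(u)}U_m(v)\,\lambda(dv)\le C\vartheta\,t_k^\pm .\tag{3.8}$$
The last inequality uses $m\le m(v)$ and (3.3).

Next, let $v\in\Gamma_k^\sigma(u)$ and $v'\in\Gamma_i^{\sigma'}(u)$, where $\sigma,\sigma'$ are signs and $Kr_i\le\eta r_k$. By (3.5), $\delta_k(y'-x)\le1$. So 3(c) applies to the triple $(y,x,y')$ with $w=-\sigma w_k$. It shows that, given $Y_m(v')-Y_m(u)$, the event $E_v$ has probability at most $C(r_m/r_k)^D$. Hence
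$$\mathbb E\big[\Xi_k^\sigma\,\Xi_i^{\sigma'}\big]\le Ct_k^\sigma t_i^{\sigma'}.$$
In the products not covered by this estimate, $|i-k|$ is bounded, and we use $2ab\le a^2+b^2$ with (3.8). By (3.6), we conclude that $\mathbb E\,\Xi(u)^2\le C\vartheta^2$.

Choose $u$ independently, with law $\lambda|_S/\lambda(S)$. Then $\Xi(u)$ has mean at least $c\vartheta$ and second moment at most $C\vartheta^2$. By the Paley–Zygmund inequality, $\Xi(u)\ge c\vartheta/2$ with probability bounded below. For large $\Lambda$, (3.7) then shows that the cell $S'$ containing $u$ is crowded. ∎

Let $\nu_S$ be the image of $\lambda|_S$ under $Y$. We call $S'$ *absorbed* if
$$Y(S')\subset O(S):=\{\mathcal M\nu_S\ge\theta\Lambda^{-3D-4}\}.$$
By (F3), for every realization,
$$|O(S)|\le C\theta^{-1}\Lambda^{3D+4}\lambda(S).\tag{3.9}$$

**Lemma 3.2.** *After increasing $\Lambda_0$ if necessary, for $\Lambda\ge\Lambda_0$ the probability that $S'$ is crowded but not absorbed is at most $Ce^{-c\Lambda^2}$.*

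*Proof.* By (F1), $\operatorname{diam}Y(S')\le\Lambda r_{n'}$ outside an event of probability $Ce^{-c\Lambda^2}$.

Consider the event that $m$ is the first index witnessing that $S'$ is crowded. These events are disjoint for different $m$. Each belongs to $\mathcal F_m$, the set $B_m$ is determined by $\mathcal F_m$, and $X_{>m}$ is independent of $\mathcal F_m$. By (F1) and Markov's inequality, except with conditional probability $Ce^{-c\Lambda^2}$, we have $|X_{>m}|\le\Lambda r_m$ on all of $S'$ and on a subset of $B_m$ carrying half of its mass.

The image of this subset under $Y$ lies within distance $(\Lambda^2+3\Lambda)r_m$ of every $z\in Y(S')$. Hence $\mathcal M\nu_S(z)\ge c\theta\Lambda^{-3D-3}$, and $S'$ is absorbed. ∎

*Covering argument*

*Proof of Proposition 3.1.* Fix $\varepsilon>0$. Since $p_k(x,a)\asymp g_k\mu(Q_k(a))$, where $Q_k(a)$ is the dyadic cube of side $r_k$ containing $a$, Lemma 6.1 provides $\mu$ and $n_*$ such that
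$$\sum_{k=0}^{n_*}p_k\ge1\ \text{ on }I\times A,\qquad|\lambda|:=\lambda(I\times A)\le C(\mathrm{Cap}_{\mathfrak g}(A)+\varepsilon).$$
For $i\ge1$, put $\theta_i=1/(i(i+1))$ and $\Lambda_i=\Lambda_0+i$. Define $n_0=0$ and
$$n_i(u)=\min\Big\{n\ge n_{i-1}(u):\ \sum_{k=n_{i-1}(u)}^np_k(u)\ge\theta_i\Big\}.$$
By induction, $\sum_{k<n_i}p_k\le\theta_1+\dots+\theta_i$ and $n_i\le n_*$, because $\sum_i\theta_i=1$.

The cells $S_{n_i(u)}(u)$ form a partition $\mathcal P_i$ of $I\times A$ that refines $\mathcal P_{i-1}$. A cell may appear in several generations. Each $S\in\mathcal P_{i-1}$ is partitioned by $\mathcal P_i$ as in (3.1), with $\theta=\theta_i$. We use $\theta_i$ and $\Lambda_i$ to define the crowded and absorbed cells of $\mathcal P_i$, and the sets $O_i(S)$.

Fix $i_0$. Let $\pi_i$ be the expected mass of the points whose cells in generations $i_0+1,\dots,i$ are all uncrowded. For $S\in\mathcal P_{i-1}$ of level $n$, the crowding of $S$ and of its ancestors is determined by $\mathcal F_n$. Lemma 3.1 therefore gives
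$$\pi_{i_0}=|\lambda|,\qquad \pi_i\le(1-c_0)\pi_{i-1}+Ce^{-ci^2}|\lambda|\quad(i>i_0).$$

Call a cell of $\mathcal P_i$ *free* if neither it nor any of its ancestors is absorbed. All cells of $\mathcal P_0$ are free. Taking $i_0=\lfloor i/2\rfloor$, and applying Lemma 3.2 in generations $i_0+1,\dots,i$, we get
$$\mathbb E\sum_{S\in\mathcal P_i\text{ free}}\lambda(S)\le Ce^{-ci}|\lambda|.\tag{3.10}$$

For $i\ge1$, the cells of $\mathcal P_i$ have positive mass, by the minimality of $n_i$, and they all belong to a fixed finite family. So (3.10) implies that almost surely some generation has no free cell. Considering the first absorbed cell that contains each point, we find
$$Y(I\times A)\subset\bigcup_{i\ge1}\ \bigcup_{S\in\mathcal P_{i-1}\text{ free}}O_i(S).$$
By (3.9) and (3.10),
$$\mathbb E|Y(I\times A)|\le C|\lambda|\sum_{i\ge1}\theta_i^{-1}\Lambda_i^{3D+4}e^{-ci}\le C|\lambda|.$$
Letting $\varepsilon\downarrow0$ ends the proof. ∎

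*Proof of Theorem 3.1.* By compactness, we may replace $I$ by a small box that is a neighbourhood in $I$ of a given point $x_0$. Choose $k$ such that $\zeta=X_k(x_0)$ is non-degenerate, and write $\mathbb E(X(x)\mid\zeta)=\psi(x)\zeta$. The function $\psi$ is $C^1$ and $\psi(x_0)=1$, so we may assume $\psi\ge1/2$.

Set $Y(x,a)=(f(x)+X(x)-a)/\psi(x)$. The field $Y-\zeta$ is independent of $\zeta$, and $f+X$ hits $A$ if and only if $-\zeta\in(Y-\zeta)(I\times A)$. Since $\zeta$ has a bounded density, this event has probability at most $C\,\mathbb E|Y(I\times A)|$. By Remark 3.1, Proposition 3.1 applies to $Y$. ∎

### 3.2. Lower bounds for hitting probabilities

The lower bound is the usual second moment estimate (see [1, 9]). We include it because, with the kernel $\mathfrak g$, no growth restriction is needed.

**Proposition 3.2.** *Suppose that on some box $I'\subset I$,*
$$\|X(x)-X(y)\|\asymp\rho(x,y),\qquad\inf_{\alpha\in\mathbb R}\|X(x)-\alpha(X(y)-X(x))\|\ge c.\tag{3.11}$$
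*Then $\mathbb P((f+X)(I)\cap A\ne\emptyset)\ge c\,\mathrm{Cap}_{\mathfrak g}(A)$ for all Borel sets $A\subset[-N,N]^D$.*

*Proof.* Let $A$ be compact, let $\mu$ be a probability measure on $A$, and let $\varepsilon\in(0,1)$. The event $E_{x,a}=\{|f(x)+X(x)-a|\le\varepsilon\}$ has probability at least $c\varepsilon^D$. Conditioning on $X(y)-X(x)$ and using (F2),
$$\mathbb P(E_{x,a}\cap E_{y,b})\le C\varepsilon^{2D}(\rho(x,y)\vee|a-b|)^{-D}.$$
By (2.2), the integral of the right-hand side over $(x,y)\in I'\times I'$ is at most $C\varepsilon^{2D}\mathfrak g(a-b)$. By the Cauchy–Schwarz inequality, $\int_{I'\times A}1_{E_{x,a}}\,dx\,\mu(da)$ is positive with probability at least $c/\mathcal E(\mu)$. Let $\varepsilon\downarrow0$ and use the continuity of the paths. ∎

## 4. Stationary fields and fields with stationary increments

In this section, the components of $X$ are independent copies of
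$$\int_{\mathbb R^d}(e^{i\xi\cdot x}-\iota)\,\widehat W(d\xi),\tag{4.1}$$
where $\widehat W$ is a Hermitian Gaussian random measure with symmetric spectral measure $F$. In the stationary case, $\iota=0$ and $F$ is finite. In the case of stationary increments, $\iota=1$ and $\int(1\wedge|\xi|^2)\,dF<\infty$. We assume (1.1) for small $|x-y|$, and take a continuous version. A box is *admissible* if $\|X(x)\|>0$ on it.

**Theorem 4.1.** *The following statements are equivalent.*

1. *Condition (R) holds.*
2. *For all $D$, $N$ and every admissible box $I$, there are $c,C>0$ such that, for all Borel sets $A\subset[-N,N]^D$,*
$$c\,\mathrm{Cap}_{\mathfrak g}(A)\le\mathbb P(X(I)\cap A\ne\emptyset)\le C\,\mathrm{Cap}_{\mathfrak g}(A).$$
3. *For all $D$ and every admissible box $I$, compact sets of zero $\mathfrak g$-capacity are polar for $X$ restricted to $I$.*

*If (R) fails and $2^D>\sup_\tau V(\tau)/V(\tau/2)$, there is a $G_\delta$ set of zero $\mathfrak g$-capacity that $X$ hits almost surely on every box.*

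Statement 2 clearly implies statement 3. By inner regularity, the last assertion shows that 3 implies 1. It remains to prove that 1 implies 2, and the last assertion.

Put $|\xi|_k=\max_j\ell_{j,k}|\xi_j|$. Averaging $\mathfrak d(0,te_j)^2$ over $t\in[0,\ell_{j,k}]$, and using $1\wedge t^2\le C(1-\frac{\sin t}t)$, we obtain
$$\int(1\wedge|\xi|_k^2)\,F(d\xi)\le Cr_k^2,\qquad k\ge0.\tag{4.2}$$
Define the shells $E_0=\{|\xi|_0\le1\}$ and $E_k=\{|\xi|_k\le1<|\xi|_{k-1}\}$, $k\geq 1$.

### 4.1. Sufficiency of (R)

By Theorem 3.1, Proposition 3.2 and compactness, it is enough to check $(H_X)$ and (3.11) on a small box $I$ around a point $x_0$ with $\|X(x_0)\|>0$. Condition 1 of $(H_X)$ is clear.

Let $F^\circ$ be the restriction of $F$ to an annulus $\{1/K\le|\xi|\le K\}$, with $K$ so large that $\int(1-\iota\cos\xi\cdot x_0)\,dF^\circ>0$. For $y,y'$ near $x_0$ and $\alpha\in\mathbb R$,
$$\big\|e^{i\xi\cdot y}-\iota-\alpha(e^{i\xi\cdot y'}-e^{i\xi\cdot y})\big\|_{L^2(F^\circ)}\ge\Big\|\cos\tfrac{\xi\cdot(y-y')}2-\iota\cos\tfrac{\xi\cdot(y+y')}2\Big\|_{L^2(F^\circ)}\ge c.\tag{4.3}$$
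The first inequality follows by multiplying by $e^{-i\xi\cdot(y+y')/2}$ and taking real parts. This proves (3.11).

*The decomposition.* Let $X_k$ be independent fields of the form (4.1), with spectral measures
$$1_{E_k}(F-F^\circ)+\tfrac34r_k^2F^\circ .$$
These measures add up to $F$, so we may take $X=\sum_kX_k$. By (4.2), $\|X_{>n}(x)\|\le Cr_n$.

The spectrum of $X_{\le n}$ lies in $\{|\xi|_n\le C\}$. Hence, by (4.2), in the variables $x_j/\ell_{j,n}$ each derivative of $X_{\le n}$ of a given positive order has norm at most $Cr_n$. Sobolev's embedding now gives condition 2.

*Condition 3(a).* Fix a small $\varepsilon\le1/2$. By (2.1), if $L'$ is large enough, then for every $k\ge L'$ there is an index $j_k$ with
$$s_{j_k,k}\le\varepsilon\,s_{j_k,k-L'}.$$
If $j_k=j_{k'}=j$ and $k'\ge k+L'$, then $s_{j,k'}\le s_{j,k}/2$. So the sum in 3(a) is at most $2dL'$.

*Conditions 3(b) and 3(c).* The increment of $X$ along $w_k$ has norm comparable to $r_k$. That of $X_{\le k-L'}$ has norm at most $C\ell_{j_k,k}/s_{j_k,k-L'}\le C\varepsilon r_k$. That of $X_{>k+L'}$ has norm at most $C2^{-L'}r_k$. We fix $\varepsilon$ small, and then $L'$ large.

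Let $G_k$ be the spectral measure of $\sum_{k-L'<i\le k+L'}X_i$, and let $\varphi(\xi)=1-\cos\xi\cdot w_k$. We have just shown that $\int\varphi\,dG_k\ge cr_k^2$. Together with (4.2), this gives $G_k(\mathbb R^d)\asymp r_k^2$. By the Cauchy–Schwarz inequality, $\int\varphi^2dG_k\ge c'r_k^2$.

For $k\ge L\ge L'$, the spectral measure $F_k$ of $Z_k$ dominates both $G_k$ and $G_{k-L+L'}$. Also $\int\varphi\,dF_k\le\int\varphi\,dF\le Cr_k^2$. Therefore
$$\inf_\gamma\int(\varphi-\gamma)^2dF_k=\int\varphi^2dF_k-\frac{(\int\varphi\,dF_k)^2}{F_k(\mathbb R^d)}\ge(c'-C4^{L'-L})r_k^2.$$
Fix $L$ so large that the right-hand side is at least $c'r_k^2/2$. By Lemma 6.2, conditions 3(b) and 3(c) hold on $\mathbb R^d$ for the stationary field $\tilde Z_k$ with spectral measure $F_k$. If $\iota=0$, the proof is complete.

If $\iota=1$, then $Z_k=\tilde Z_k-\tilde Z_k(0)$ and $\|\tilde Z_k(0)\|\le Cr_k$. Consider the norm in 3(c), or the one in 3(b) with $\alpha'=0$ and $y'=y$. Put $\gamma=\alpha+\alpha'$. This norm is at least
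$$(\eta-C|1-\gamma|)\,r_k.$$
On the other hand, $F_k\ge\frac34r_k^2F^\circ$. Replacing $x$ by $y$ in $L^2(F^\circ)$ and using (4.3), we see that the norm is also at least
$$(c|1-\gamma|-C\operatorname{diam}I)\,r_k.$$
If $I$ is small, the larger of these two bounds exceeds a fixed positive multiple of $r_k$. Thus $(H_X)$ holds. ∎

### 4.2. Necessity of (R)

Assume that (R) fails and that $2^D>\sup_\tau V(\tau)/V(\tau/2)$. Then $D>d$ and $\sum_{m\le k}g_m\le Cg_k$.

*Step 1. A scale at which $X$ is almost affine.* Since (2.1) fails, for every $L$ there is $n$ such that $s_{j,n+3L}\ge s_{j,n}/2$ for all $j$. Put $\bar n=n+3L$. For $n\le k\le\bar n$ we have $|\xi|_k\le2^{\bar n-k+1}|\xi|_{\bar n}$, and so
$$\sum_{k=n}^{\bar n}r_k^{-2}(1\wedge|\xi|_k^4)\le Cr_{\bar n}^{-2}(1\wedge|\xi|_{\bar n}^2).$$
By (4.2), there is $k=k(L)\in[n+L,n+2L]$ with
$$\int(1\wedge|\xi|_k^4)\,dF\le Cr_k^2/L.$$

Let $R$ be a box with centre $x_R$ and half-sides $\ell_{j,k}$. For $h\in[-1,1]^d$, write
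$$r_k^{-1}\big(X(x_R+(\ell_{j,k}h_j)_j)-X(x_R)\big)=Jh+\mathcal R(h),$$
where $J$ is the rescaled Jacobian matrix at $x_R$ of the part of $X$ with spectrum in $\{|\xi|_k\le1\}$. Then $\|\mathcal R(h)\|^2\le C/L$. By doubling, the covering numbers for $\mathcal R$ are polynomially bounded, uniformly in $L$. Dudley's bound gives $\mathbb E\sup|\mathcal R|\to0$ as $L\to\infty$. By (1.1), for large $L$ the i.i.d. rows of $J$ have a covariance matrix with eigenvalues in a fixed interval $[c,C]$.

*Step 2. A thin plate.* Let
$$A_L=(-r_{k+L},r_{k+L})^d\times(-r_k,r_k)^{D-d}.$$
For $k\le m\le k+L$, this set is covered by $C2^{(m-k)(D-d)}$ sets of diameter $r_m$. Hence every probability measure on $A_L$ gives mass at least $c2^{-(m-k)(D-d)}$ to the pairs at distance at most $r_m$. Since $g_m2^{-(m-k)(D-d)}\ge g_k/2$, (2.2) yields
$$\mathrm{Cap}_{\mathfrak g}(A_L)\le\frac C{Lg_k}.\tag{4.4}$$

Fix $\varepsilon>0$, and let the subscript $1$ denote the first $d$ rows. There is $K=K(\varepsilon)\geq1$ such that $J$ and $J_1^{-1}$ have operator norm at most $K$ with probability at least $1-\varepsilon/2$. Put $\delta=1/(5K^2)$. For large $L$, we have $\sup|\mathcal R|\le\delta$ with probability at least $1-\varepsilon/2$.

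On these two events, for $|z|\le\delta$, the map $h\mapsto J_1^{-1}(z_1-\mathcal R_1(h))$ sends the closed ball of radius $2K\delta$ into itself. By Brouwer's theorem it has a fixed point $h$, and then $r_k(Jh+\mathcal R(h)-z)\in A_L$. Thus, with probability at least $1-\varepsilon$,
$$X(R)-A_L\supset B_{\delta r_k}(X(x_R)).\tag{4.5}$$

Fix a small box $I$. For large $L$, it contains $M\asymp1/V(r_k)$ disjoint boxes $R$ of this shape. By (F2), the expected number of pairs $(R,R')$ with $|X(x_R)-X(x_{R'})|\le2r_k$ is at most
$$CM\sum_{m\le k}g_m/g_k\le CM.$$
By Markov's inequality, with probability at least $1-3\varepsilon$ there are at most $CM/\varepsilon$ such pairs and (4.5) holds for half of the boxes. Applying the Cauchy–Schwarz inequality to the sum of the indicators of the balls in (4.5), we obtain, for large $L$,
$$\mathbb P\big(g_k\,|X(I)-A_L|\ge c\varepsilon\delta^D\big)\ge1-3\varepsilon.\tag{4.6}$$

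*Step 3. Construction of the set.* For $i\ge1$, take $L=16^i$. Let $\Pi_i$ be a Poisson process on $\mathbb R^D$ with intensity $4^ig_{k(L)}$, independent of $X$. Define the open sets $O_i=\Pi_i+A_L$, and let $O=\limsup_iO_i$. By (4.6),
$$\mathbb P(X(I)\cap O_i=\emptyset)=\mathbb E\exp\big(-4^ig_{k(L)}|X(I)-A_L|\big)\longrightarrow0.$$
So almost surely, for every small box $I$ with rational vertices, $X(I)$ meets infinitely many $O_i$. The open sets $\bigcup_{i\ge i_0}X^{-1}(O_i)$ are then dense, and by Baire's theorem $X^{-1}(O)$ is dense.

Let $\mu$ have finite energy. For disjoint Borel sets $B_l$, we have $\mu(B_l)^2\le\mathcal E(\mu|_{B_l})\mathrm{Cap}_{\mathfrak g}(B_l)$ and $\sum_l\mathcal E(\mu|_{B_l})\le\mathcal E(\mu)$. By the Cauchy–Schwarz inequality,
$$\mu(O_i\cap[-N,N]^D)^2\le\mathcal E(\mu)\,\kappa_{i,N},$$
where
$$\kappa_{i,N}=\#\big(\Pi_i\cap[-N-1,N+1]^D\big)\,\mathrm{Cap}_{\mathfrak g}(A_L).$$
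By (4.4), $\mathbb E\kappa_{i,N}\le C_N4^{-i}$. Hence almost surely $\sum_i\kappa_{i,N}^{1/2}<\infty$ for all $N$. On this event, the Borel–Cantelli lemma gives $\mu(O)=0$ for every $\mu$ of finite energy, that is, $\mathrm{Cap}_{\mathfrak g}(O)=0$.

By Fubini's theorem, almost every realization of $(\Pi_i)$ gives a set with the required properties. The proof of Theorem 4.1 is complete. ∎

### 4.3. Polarity of points and examples

A singleton has zero capacity if and only if $\mathfrak g(0)=\infty$. This gives the following test.

**Corollary 4.1.** *Under (R), points are polar for $X$ on an admissible box if and only if*
$$\int_0^1\frac{V(\tau)}{\tau^{D+1}}\,d\tau=\infty,\quad\text{or equivalently}\quad\int_{|h|\le1}\frac{dh}{\rho(0,h)^{D}}=\infty.$$

A function that is regularly varying at $0$, with index in $(0,1)$, is comparable near $0$ to a concave doubling gauge, and (R) then holds. Hence the corollary contains Conjecture 1.7 of [8].

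**Example 4.1.** Let $q_j(\tau)=\tau^{H_j}$, with $H_j\in(0,1]$. Condition (R) holds if and only if some $H_j<1$. The relevant capacity is then $\mathrm{Cap}_{D-Q}$, with $Q=\sum_j1/H_j$. This includes fractional Brownian motion.

**Example 4.2.** Let $H\in(0,1)$, and let $\zeta_k,\zeta_k'$ be independent standard Gaussian vectors. The process
$$X(t)=\sum_{k\ge0}2^{-kH}(\zeta_k\cos2^kt+\zeta_k'\sin2^kt)$$
satisfies (1.1) with $q(\tau)=\tau^H$. Being a lacunary series, it is determined by its values on any interval, so it is not strongly locally nondeterministic. Nevertheless, for $H=1/2$ it has exactly the same polar sets as Brownian motion.

**Example 4.3.** If every gauge equals $\tau(\log(e/\tau))^{1/2}$, the gauge that motivates [9], then (R) fails. For large $D$, capacity does not characterize polarity. One additional rough variable restores the characterization, as in Theorem 5.2 below.

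## 5. Linear wave and heat equations

Here the parameter is $(t,x)\in I=[t_0,T]\times[-M,M]^{\bar d}$, with $0<t_0<T$, so that $d=1+\bar d$. In both examples $q_1(\tau)=\tau^\nu$ with $\nu\in(0,1)$. We take $j_k=1$, so 3(a) holds.

In both examples, the variance of $X(t,x)$ is a positive Lipschitz function of $t\in[t_0,T]$ alone. The covariance between $X(t,x)$ and a small increment starting at $(t,x)$ is then $o(\rho)$. So (3.11) on a small box follows from (1.1). It remains to check conditions 2, 3(b) and 3(c).

### 5.1. The wave equation

Let the components of $X$ be independent solutions of
$$\partial_t^2u=\Delta u+\dot W,\qquad u(0,\cdot)=\partial_tu(0,\cdot)=0.$$
The noise is white in time and has spatial covariance $|x|^{-\beta}$, with $0<\beta<2\wedge\bar d$. Up to a constant factor, the covariance of $u$ is
$$\int_0^{t\wedge s}dr\int_{\mathbb R^{\bar d}}e^{i\xi\cdot(x-y)}\,\frac{\sin((t-r)|\xi|)\sin((s-r)|\xi|)}{|\xi|^2}\,|\xi|^{\beta-\bar d}d\xi.\tag{5.1}$$
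By [7, Proposition 4.1], (1.1) holds on $I$ with $q_j(\tau)=\tau^\nu$ for all $j$, where $\nu=1-\beta/2$.

**Theorem 5.1.** *For all $\bar d,D\ge1$ and $N>0$, uniformly over Borel sets $A\subset[-N,N]^D$,*
$$\mathbb P(X(I)\cap A\ne\emptyset)\asymp\mathrm{Cap}_{D-\frac{2(\bar d+1)}{2-\beta}}(A).$$

*Proof.* Write $\ell_n=r_n^{1/\nu}$, and let $X_{\le n}$ be the solution driven by the spatial frequencies $|\xi|\le1/\ell_n$ of the noise. The successive differences $X_k$ are independent. By (5.1), $\|X_{>n}(t,x)\|^2\le C\ell_n^{2-\beta}=Cr_n^2$.

The first-order mean square derivatives of $X_{\le n}$ have variance at most $C\ell_n^{-\beta}=Cs_{j,n}^{-2}$. Their increments over a distance $h\le C\ell_n$ have variance at most $C\ell_n^{-\beta}(h+h^2/\ell_n^2)$. Dudley's bound gives their continuity and condition 2.

Take three points $(t_p,x_p)\in I$ and real numbers $\alpha_p$. Put $z_\pm=\sum_p\alpha_pe^{i(\xi\cdot x_p\pm t_p|\xi|)}$. For $|\xi|\ge2/t_0$,
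$$\int_0^{t_0}\Big|\sum_p\alpha_pe^{i\xi\cdot x_p}\sin((t_p-r)|\xi|)\Big|^2dr\ge\frac{t_0-|\xi|^{-1}}4\big(|z_+|^2+|z_-|^2\big)\ge\frac{t_0}8|z_+|^2.$$
Thus, for $L$ large, (6.1) holds with $\kappa=1$. The measure $F_k$ is the image, under $\xi\mapsto(|\xi|,\xi)$, of $c|\xi|^{\beta-\bar d-2}d\xi$ restricted to $\{1<\ell_k|\xi|\le2\}$. The left-hand side of (6.2) equals
$$c\,r_k^2\,\inf_\gamma\int_1^2(\cos r-\gamma)^2r^{\beta-3}dr,$$
and this infimum is positive. Lemma 6.2, Theorem 3.1 and Proposition 3.2 give the result. ∎

### 5.2. The heat equation with fractional noise

Let the components of $X$ be independent solutions of
$$\partial_tu=\Delta u+\dot W,\qquad u(0,\cdot)=0.$$
The noise is fractional in time, with Hurst index $H\in(1/2,1)$. Its spatial spectral measure satisfies $\mu(d\xi)\asymp|\xi|^{\beta-\bar d}d\xi$, with $0<\beta\le\bar d$ and $\beta<4H$. This is the equation of [9, Section 4], where $\beta$ is written $d-\alpha$.

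Put $\nu=H-\beta/4$. By [9, Theorem 4.1], (1.1) holds on $I$ with $q_1(\tau)=\tau^\nu$ and, in each space variable,
$$q_2(\tau)=\begin{cases}\tau^{1\wedge2\nu},&\nu\ne1/2,\\ \tau(\log(e/\tau))^{1/2},&\nu=1/2.\end{cases}$$
A bounded initial condition adds to $X$ a function $f$ that is smooth on $I$.

**Theorem 5.2.** *For all $D\ge1$ and $N>0$, uniformly over Borel sets $A\subset[-N,N]^D$,*
$$\mathbb P((f+X)(I)\cap A\ne\emptyset)\asymp\mathrm{Cap}_{\mathfrak g}(A).$$
*If $\nu\ne1/2$, points are polar if and only if $D\ge\frac1\nu+\frac{\bar d}{1\wedge2\nu}$. If $\nu=1/2$, the critical dimension is $D=\bar d+2$, and points are polar in that dimension if and only if $\bar d\le2$.*

*Proof.* Taking Fourier transforms in time and space gives the representation in law
$$u(t,x)=\int e^{i\xi\cdot x}\big(e^{i\tau t}-e^{-t|\xi|^2}\big)\widehat W(d\tau,d\xi),\qquad F(d\tau,d\xi)=\frac{c\,|\tau|^{1-2H}}{\tau^2+|\xi|^4}\,d\tau\,\mu(d\xi).$$
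Let $X_k$ be the part of the integral over the shell $E_k\subset\mathbb R^{1+\bar d}$ of Section 4. The field $X_0$ is smooth.

The marginals of $F$ have densities comparable to $|\tau|^{-1-2\nu}$ and $|\xi|^{-\bar d-4\nu}$. Hence the restriction of $F$ to $E_0^c$ is finite and satisfies (4.2). Each derivative in $(t,x)$ of $e^{i\xi\cdot x-t|\xi|^2}$ is bounded for $t\ge t_0/2$, uniformly in $\xi$. Condition 2 now follows as in Section 4.1.

Take $L$ large and $k\ge L$, and write $\ell=\ell_{1,k}$. Since $\ell_{2,k}\le\ell^{1/2}$, the spectrum of $Z_k$ contains the region $\{1<\ell\tau\le4,\ \ell|\xi|^2\le1\}$. On this region, $F\asymp\ell^{1+2H}d\tau\,\mu(d\xi)$. For fixed $\xi$, set
$$\Phi(\tau)=\sum_p\alpha_pe^{i\xi\cdot x_p}\big(e^{i\tau t_p}-e^{-t_p|\xi|^2}\big).$$
Then
$$2\Phi(\tau)-\Phi(\tau+\tfrac1T)-\Phi(\tau-\tfrac1T)=\sum_p\alpha_p\kappa(t_p)e^{i(\tau t_p+\xi\cdot x_p)},$$
where $\kappa(t)=2-2\cos(t/T)$ is bounded below on $[t_0,T]$.

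Hence (6.1) holds when $F_k$ is a small multiple of $F$ restricted to $\{2\le\ell\tau\le3,\ \ell|\xi|^2\le1\}$. The $\tau$-marginal of $F_k$ has density comparable to $\ell r_k^2$ on $[2/\ell,3/\ell]$, which gives (6.2). The two-sided bound follows from Lemma 6.2, Theorem 3.1 and Proposition 3.2.

The statements on points follow by computing $\mathfrak g(0)$. For $\nu=1/2$, we have $V(\tau)\asymp\tau^{\bar d+2}(\log(e/\tau))^{-\bar d/2}$. ∎

## 6. Auxiliary lemmas

**Lemma 6.1.** *Let $A\subset[-N,N]^D$ be compact and non-empty, and let $\varepsilon>0$. There are $n_*$ and a measure $\mu$ on $A$ such that $\mu(A)\le C\,\mathrm{Cap}_{\mathfrak g}(A)+\varepsilon$ and*
$$\sum_{k=0}^{n_*}g_k\,\mu(Q_k(a))\ge1\quad\text{for every }a\in A.$$

*Proof.* Consider the quadratic form
$$\mathcal E_n(\mu)=\sum_{k=0}^ng_k\sum_Q\mu(Q)^2,$$
where the inner sum runs over the dyadic cubes of side $r_k$. It depends on finitely many masses, so it attains its minimum $\epsilon_n>0$ over probability measures on $A$ at some $\mu_n$. Differentiating along $(1-t)\mu_n+t\delta_a$ at $t=0$ gives
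$$\sum_{k\le n}g_k\,\mu_n(Q_k(a))\ge\epsilon_n,\qquad a\in A.$$

For any measure $\mu$, we have $\mu\otimes\mu\{|a-b|\le r_k\}\le3^D\sum_Q\mu(Q)^2$. Also $\epsilon_n\ge\epsilon_0\geq c(N)$. Regard $\mathfrak g$ as a function of $|z|$. By (2.2), for $m\le n$, the energy of $\mu_n$ for the continuous kernel $\mathfrak g(|z|\vee r_m)$ is at most $C\epsilon_n$.

The sequence $(\epsilon_n)$ is nondecreasing. Passing to a weak limit point of $(\mu_n)$, and then letting $m\to\infty$, we get $1/\mathrm{Cap}_{\mathfrak g}(A)\le C\lim_n\epsilon_n$. It suffices to take $\mu=\mu_{n_*}/\epsilon_{n_*}$ with $n_*$ large. ∎

**Lemma 6.2.** *Suppose that there are a function $\kappa\ge c>0$ on $I$ and finite measures $F_k$, $k\ge L$, such that, for all $x_p\in I$ and $\alpha_p\in\mathbb R$,*
$$\Big\|\sum_{p=1}^3\alpha_pZ_k(x_p)\Big\|^2\ge\int\Big|\sum_{p=1}^3\alpha_p\kappa(x_p)e^{i\xi\cdot x_p}\Big|^2F_k(d\xi),\tag{6.1}$$
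$$\inf_{\gamma\in\mathbb R}\int(\cos\xi\cdot w_k-\gamma)^2F_k(d\xi)\ge cr_k^2.\tag{6.2}$$
*Then conditions 3(b) and 3(c) of $(H_X)$ hold.*

*Proof.* Let $\|\cdot\|_k$ be the norm of $L^2(F_k)$. Define
$$\delta_k(h)=(\varepsilon r_k)^{-1}\|e^{i\xi\cdot h}-1\|_k,$$
with $\varepsilon$ to be chosen. This function is continuous, even and subadditive.

Put $z=e^{i\xi\cdot(y-x)}$ and $z'=e^{i\xi\cdot(y'-x)}$. Factoring out $\kappa(x)e^{i\xi\cdot x}$ in (6.1) and renaming the coefficients, we only need to bound $\|1-\alpha z\|_k$ and $\|1-\alpha z-\alpha'z'\|_k$ from below.

For $\alpha>0$, we have $|1-z|\le|1-\alpha z|+|\alpha-1|\le2|1-\alpha z|$. This gives 3(b).

For 3(c), put $b=(z+z')/2$ and $\gamma=\alpha+\alpha'$. Since $|b|\le1$ and $\mathrm{Re}(\bar b(z-z'))=0$,
$$|1-\alpha z-\alpha'z'|\ge\big|\mathrm{Re}\big(\bar b(1-\alpha z-\alpha'z')\big)\big|=\big|\mathrm{Re}\,b-\gamma|b|^2\big|.$$
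The assumptions of 3(c) give $\|b-e^{i\xi\cdot w}\|_k\le2\varepsilon r_k$. Hence
$$\|1-\alpha z-\alpha'z'\|_k\ge\|\cos\xi\cdot w_k-\gamma\|_k-(2+4|\gamma|)\varepsilon r_k.$$
The first term on the right is at least $c'(1+|\gamma|)r_k$. For $|\gamma|\le2$, this is (6.2). For $|\gamma|>2$, it follows from $F_k(\mathbb R^d)\ge cr_k^2$, which is a consequence of (6.2) with $\gamma=0$. Taking $\varepsilon=c'/8$ completes the proof. ∎
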